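\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\Dd}{\Delta_\delta}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title[Blow-up for the Zakharov--Rubenchik system]{Finite time blow-up solutions to the Zakharov--Rubenchik/Benney--Roskes system}
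\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth solutions to the Zakharov--Rubenchik/Benney--Roskes system that blow up in finite time, at a point in dimension two and on a circle in dimension three. We assume only that the dispersion is elliptic, that the coupling to the density is non-zero, and that the effective cubic term is focusing. The singularity travels at a velocity selected by the coupling constants, which may be subsonic, sonic or supersonic. In dimension two, when the coupling to the density is at least as strong as that to the velocity, the focusing condition is also necessary, and we find the exact mass threshold between global existence and blow-up.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the formation of singularities in the Zakharov--Rubenchik system
\begin{equation}\label{ZR}
\begin{aligned}
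 &i(\pa_t+c_g\pa_1)\psi+\Dd\psi=(q|\psi|^2+\beta\rho+\alpha\pa_1\phi)\psi,\\
 &\pa_t\rho+\Delta\phi+\alpha\pa_1|\psi|^2=0,\\
 &\pa_t\phi+\rho+\beta|\psi|^2=0.
\end{aligned}
\end{equation}
Here $x=(x_1,x')\in\R\times\R^{d-1}$, $d=2,3$, and
$$\Dd=\delta_1\pa_1^2+\delta_2\Delta_{x'}.$$
The unknown $\psi$ is complex valued, $\rho$ and $\phi$ are real valued, and $c_g,\delta_1,\delta_2,q,\alpha,\beta$ are real constants. The speed of sound and the background density are normalized to one.

Zakharov and Rubenchik \cite{ZR72} derived \eqref{ZR} as the general Hamiltonian model for a high frequency wave packet, with envelope $\psi$ and group velocity $c_g$, interacting with sound waves of density $\rho$ and velocity potential $\phi$. Benney and Roskes \cite{BR69} had obtained a system of the same form for water waves; see also \cite{L13}. Two classical models descend from it. The Zakharov system is the case $q=\alpha=0$, $\delta_1=\delta_2$. The Davey--Stewartson system arises if the acoustic field is assumed to travel at the group velocity.

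In dimension one the Cauchy problem for \eqref{ZR} is globally well posed \cite{O03,LM09}. In dimensions two and three, local well-posedness is due to Ponce and Saut \cite{PS05}. Perturbations of line solitary waves are treated in \cite{LMS18}, and the instability of standing waves in \cite{QC20}.

Much is known about blow-up for the two reduced models. For the elliptic Davey--Stewartson system it follows from a virial identity \cite{GS90}. For the Zakharov system on $\R^2$, Glangetas and Merle \cite{GM1,GM2} found exact radial self-similar solutions and determined the mass threshold. These solutions were transplanted to the torus by Kishimoto and Maeda \cite{KM13}, and their stability was recently proved by Ghoul, Liu and Masmoudi \cite{GLM26}. Blow-up solutions were constructed in dimension four by Krieger and Schmid \cite{KS24}, and in dimension three by Yin \cite{Y26}. Liu \cite{Liu26} proved finite time blow-up of radial solutions with negative energy in dimensions two and three.

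For the full system \eqref{ZR} the existence of a blow-up solution has, as far as we know, remained open; see the open questions discussed by Luong, Mauser and Saut \cite{LMS18}. The main obstruction is the lack of symmetry. If $\alpha\neq0$ or $\delta_1\ne\delta_2$, then \eqref{ZR} does not preserve radial functions, so neither ODE methods nor radial virial estimates apply. Moreover, the acoustic field of a bubble of width $\lambda$ in general carries a momentum of size $\lambda^{-2}$. Since momentum is conserved, a bubble cannot collapse while moving at an arbitrary velocity.

Here we prove that \eqref{ZR} has smooth finite time blow-up solutions, in both dimensions two and three, whenever $\delta_1,\delta_2>0$, $\beta\neq0$ and $q<\beta^2$. The constants $\alpha$ and $c_g$ are arbitrary. If $d=2$ and $|\alpha|\le|\beta|$, the condition $q<\beta^2$ is necessary as well, and we compute the infimum of the masses of blow-up solutions.

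The idea of proof comes from the work of Su and Zhang \cite{SZ} on rough Schr\"odinger equations, which builds on Merle \cite{M90} and Rapha\"el and Szeftel \cite{RS11}. One prescribes the blow-up profile at a sequence of times tending to the singular time, solves the equation away from the singularity, and controls the remainder by modulation and a generalized energy. The lesson of \cite{SZ} is that this survives the destruction of the symmetries, provided that the defect is flat at the singular point. In \cite{SZ} flatness is a hypothesis on the noise. Here we have to produce it, by correcting the profile to infinite order; compare the high order expansions in \cite{MRS14}. The passage from a point in the plane to a circle in space follows the idea of \cite{R06,HR11,Z11}.

Two further ingredients are needed. The first is a non-radial self-similar profile, whose velocity is found by balancing the force that the bubble receives from its own sound field. The second is a generalized energy which is coercive without any modulation of scale, position or velocity.\\

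{\bf Notations.}
We write $\<f,g\>=\int f\bar g\,dx$, $\|f\|=\|f\|_{L^2}$, $\<x\>=(1+|x|^2)^{1/2}$, $\hat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$, $\Box=\pa_t^2-\Delta$ and $\na_\delta=(\sqrt{\delta_1}\pa_1,\sqrt{\delta_2}\na_{x'})$. The Schwartz class on $\R^2$ is $\sS$, and $f^\perp$ denotes the $L^2$-orthogonal complement of $f$. A quantity is $\calo(t^\infty)$ if it is bounded by $C_Nt^N$ for every $N$. The positive constants $C$ and $c$ may vary from line to line.

\section{Formulation of main results}

\begin{definition}
A smooth solution to \eqref{ZR} on an interval $I$ is a solution with $\psi,\rho,\phi\in C^\infty(I;H^k(\R^d))$ for every $k$. It blows up at a finite time $T$ if it has no smooth extension up to $T$.
\end{definition}

We use the following assumptions.
\begin{enumerate}
\item[(A0)] ({\it Elliptic dispersion}) $\delta_1>0$ and $\delta_2>0$.
\item[(A1)] ({\it Focusing coupling}) $\beta\neq0$ and $\kappa:=\beta^2-q>0$.
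\end{enumerate}
Let $Q$ be the positive radial $H^1$ solution to $\Delta Q-Q+Q^3=0$ on $\R^2$. Under (A0) and (A1) we set
\begin{equation}\label{Qstar}
 Q_*(z):=\kappa^{-\frac12}Q\Big(\frac{z_1}{\sqrt{\delta_1}},\frac{z_2}{\sqrt{\delta_2}}\Big),\qquad v:=-\frac\alpha\beta .
\end{equation}

The local theory that we need is classical in nature. A proof is given in the Appendix.

\begin{theorem}\label{Thm-LWP}
Let $d=2,3$ and assume $(A0)$. Data in $\bigcap_kH^k$ generate a unique maximal smooth solution to \eqref{ZR}. It does not blow up as long as $\|\psi\|_{H^3}+\|(\rho,\na\phi)\|_{H^2}$ stays bounded. If $d=2$, it suffices that $\|\psi\|_{H^1}+\|(\rho,\na\phi)\|$ stays bounded.
\end{theorem}

\begin{theorem}\label{Thm-GWP}
Let $d=2$ and assume $(A0)$. A smooth solution to \eqref{ZR} is global if
\begin{equation}\label{subcrit}
 \big(\max\{\alpha^2,\beta^2\}-q\big)\|\psi(0)\|^2<\sqrt{\delta_1\delta_2}\,\|Q\|^2 .
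\end{equation}
If $|\alpha|<|\beta|$, it is also global when equality holds in \eqref{subcrit}.
\end{theorem}

To state the main result, fix $r_0>0$ and define the planar coordinate
$$\tilde x:=x\quad\text{if }d=2,\qquad \tilde x:=(x_1,|x'|-r_0)\quad\text{if }d=3.$$
Thus $\{\tilde x=0\}$ is a point if $d=2$, and a circle if $d=3$.

\begin{theorem}\label{Thm-blowup}
Let $d=2,3$ and assume $(A0)$ and $(A1)$. For every sufficiently small $a>0$ there exist $Q_a\in\sS$ and $v_a\in\R$ with
\begin{equation}\label{Qa}
 \|Q_a-Q_*\|_{H^2}+|v_a-v|\le Ca,
\end{equation}
and a smooth solution to \eqref{ZR} on an interval $[0,T)$, $T<\infty$, with the following behavior. Set $\lambda(t):=a(T-t)$ and
$$\Psi_a(t,x):=\frac1{\lambda(t)}Q_a\Big(\frac{\tilde x+v_a(T-t)e_1}{\lambda(t)}\Big).$$
Then, for a real function $\theta$,
\begin{equation}\label{asym}
 \|\psi(t)-e^{i\theta(t)}\Psi_a(t)\|+(T-t)\|\na(\psi(t)-e^{i\theta(t)}\Psi_a(t))\|\le C_a(T-t)^{\frac12}.
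\end{equation}
In particular, the solution blows up at time $T$, $\|\na\psi(t)\|\sim(T-t)^{-1}$, and all of its mass concentrates on $\{\tilde x=0\}$.
\end{theorem}

\begin{corollary}\label{Cor}
Let $d=2$, $\beta\ne0$, $|\alpha|\le|\beta|$, and assume $(A0)$. Then \eqref{ZR} has a smooth solution that blows up in finite time if and only if $q<\beta^2$. In that case the infimum of $\|\psi\|^2$ over such solutions is
$$\|Q_*\|^2=\frac{\sqrt{\delta_1\delta_2}}{\beta^2-q}\|Q\|^2 .$$
If $|\alpha|<|\beta|$, the infimum is not attained.
\end{corollary}

\begin{remark}
$(i)$ In the Davey--Stewartson reduction, the potential in the first equation of \eqref{ZR} is obtained by applying to $|\psi|^2$ the Fourier multiplier
$$-\kappa-\frac{(\alpha+c_g\beta)^2\xi_1^2}{|\xi|^2-c_g^2\xi_1^2}.$$
So $\kappa>0$ says that its local cubic term is focusing. If $|c_g|<1$ and $c_g\neq v$, then $Q_*$ has negative Davey--Stewartson energy, and by \cite{GS90} that model has blow-up solutions of mass less than $\|Q_*\|^2$. For $|\alpha|\le|\beta|$, Corollary \ref{Cor} shows that these singularities are absent from the parent system.

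$(ii)$ For the Zakharov system, Corollary \ref{Cor} is due to Glangetas and Merle \cite{GM1,GM2}.

$(iii)$ We do not decide whether blow-up occurs when $\beta^2\le q<\alpha^2$, nor do we find the exact threshold when $|\alpha|>|\beta|$. Blow-up for $\beta=0$, and the hyperbolic case $\delta_1\delta_2<0$ of pure gravity waves, are not treated.
\end{remark}

The proof begins with two elementary transformations. Writing $\psi$ as a new unknown times $\exp(-\frac{ic_gx_1}{2\delta_1}+\frac{ic_g^2t}{4\delta_1})$ removes $c_g$. Hence \emph{we take $c_g=0$ from now on}. Moreover, \eqref{ZR} is invariant under
\begin{equation}\label{reverse}
 (\psi,\rho,\phi)(t,x)\mapsto(\bar\psi,\rho,-\phi)(T-t,-x).
\end{equation}
So we may look for solutions on $(0,t_0]$ which become singular as $t\downarrow0$.

We use two equivalent forms of the system. With $A:=(\rho,\na\phi)$, $\bm:=(\beta,\alpha e_1)$ and the skew-adjoint operator $\mathcal D(\rho,u):=({\rm div}\,u,\na\rho)$, it reads
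\begin{equation}\label{ZR1}
 i\pa_t\psi+\Dd\psi=(q|\psi|^2+\bm\cdot A)\psi,\qquad \pa_tA+\mathcal D(A+\bm|\psi|^2)=0 .
\end{equation}
The potential $\phi$ is recovered by integrating the last equation of \eqref{ZR} in time. With $Y:=\beta\pa_t-\alpha\pa_1$, elimination of $\rho$ gives instead
\begin{equation}\label{ZR2}
 i\pa_t\psi+\Dd\psi+(\kappa|\psi|^2+Y\phi)\psi=0,\qquad \Box\phi+Y|\psi|^2=0 .
\end{equation}

For $f=t^{\mu-2}F(x/t)$ with $F\in\sS$ and $\re\mu<0$, put
\begin{equation}\label{Boxinv}
 \Box^{-1}f(t):=\int_0^\infty S(\tau)f(t+\tau)\,d\tau,\qquad S(\tau):=\frac{\sin(\tau|\na|)}{|\na|}.
\end{equation}
Since $S(\tau)$ has norm $\tau$ on $L^\infty(\R^2)$, the integral converges together with all its derivatives. Thus $\Box^{-1}$ commutes with $\pa_t$ and $\na$, and it is a two-sided inverse of $\Box$ on such functions.

\begin{definition}\label{Def-profile}
Let $P\in\sS\setminus\{0\}$ be real valued and let $\omega>0$. Define $H$ by
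$$t^{-2}H(x/t)=Y\Box^{-1}Y\big(t^{-2}P^2(x/t)\big),$$
and set
$$\calL_-:=-\Dd+\omega-\kappa P^2+H,\qquad \calL_0:=\calL_-+2qP^2 .$$
We call $(P,\omega)$ an admissible profile if $\calL_-P=0$ and, for all real $f\in H^1(\R^2)$,
\begin{equation}\label{coer}
 \<\calL f,f\>\ge c\|f\|_{H^1}^2-C\<f,P\>^2,\qquad \calL\in\{\calL_-,\calL_0\}.
\end{equation}
\end{definition}

The pair $(\calL_0,\calL_-)$ is the linearization of the Schr\"odinger equation with the acoustic field $A$ frozen. Theorem \ref{Thm-blowup} follows from the next two results.

\begin{theorem}\label{Thm-profile}
Assume $(A0)$ and $(A1)$. For every sufficiently small $a>0$ there exist $Q_a$ and $v_a$ satisfying \eqref{Qa} such that $P(y)=a^{-1}Q_a((v_ae_1-y)/a)$ and $\omega=a^{-2}$ form an admissible profile.
\end{theorem}

\begin{theorem}\label{Thm-realize}
Let $d=2,3$, assume $(A0)$, and let $(P,\omega)$ be an admissible profile. Then there is a smooth solution to \eqref{ZR} on an interval $(0,t_0]$ such that, for a real function $\theta_0$, the difference $\psi^\flat:=\psi-e^{i\theta_0}t^{-1}P(\tilde x/t)$ satisfies
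$$\|\psi^\flat(t)\|+t\|\na\psi^\flat(t)\|\le Ct^{\frac12}.$$
\end{theorem}

Let us outline the proofs. Since $Y=\beta(\pa_t+v\pa_1)$, a wave packet that moves rigidly at velocity $v$ does not excite $\phi$, even if $|v|\geq1$. A packet that also shrinks at a small speed $a$ is therefore a perturbation of $Q_*$. The only obstruction to the perturbation argument is a force in the direction $e_1$, and we show that it changes sign as the velocity varies by $\calo(a)$.

An admissible profile solves \eqref{ZR2} only to leading order. We correct it by a series in $t$ and $\log t$. At each order we have to invert a meromorphic family of Fredholm operators. We never locate its poles, because they only produce logarithms. Once the error is $\calo(t^\infty)$, any energy inequality of the form $I'\le Ct^{-1}I+\calo(t^\infty)$ is sufficient, however large $C$ is.

Section \ref{Sec-Pre} collects facts on the ground state and on the wave equation. Section \ref{Sec-App} constructs the profile and the approximate solution. The uniform estimates are proved in Section \ref{Sec-Unif}, and the main results in Section \ref{Sec-Proof}. Three auxiliary proofs are deferred to the Appendix.

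\section{Preliminaries}\label{Sec-Pre}

In this section the space variable lies in $\R^2$.

\subsection{The ground state and linearized operators}
Let
$$L_+:=-\Dd+1-3\kappa Q_*^2,\qquad L_-:=-\Dd+1-\kappa Q_*^2.$$
We recall from \cite{K89,W85} that $Q$ is unique, that $\ker L_+={\rm span}\{\pa_1Q_*,\pa_2Q_*\}$, that $L_+\ge0$ on $Q_*^\perp$, and that $L_-\geq0$ with kernel spanned by $Q_*$. If $\beta\ne0$, the forms of $L_-$ and $L_++2\beta^2Q_*^2$ are therefore strictly positive on $Q_*^\perp\setminus\{0\}$. They are compact perturbations of the form of $1-\Dd$, and so
\begin{equation}\label{coerQ}
 \<Lf,f\>\ge c\|f\|_{H^1}^2-C\<f,Q_*\>^2,\qquad L\in\{L_-,\ L_++2\beta^2Q_*^2\}.
\end{equation}
Note that $L_++2\beta^2Q_*^2=L_-+2qQ_*^2$.

We also use the following standard consequence of weighted elliptic estimates. If $\omega>0$, and $V$ is smooth with bounded derivatives and tends to zero at infinity, then
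\begin{equation}\label{decay}
 f\in L^2,\quad(-\Dd+\omega+V)f\in\sS\quad\Longrightarrow\quad f\in\sS .
\end{equation}

The next lemma, proved in the Appendix, determines a sign in the supersonic case.

\begin{lemma}\label{Lem-Gauss}
Write $\widehat{Q^2}(\xi)=f(|\xi|)$. Then $\int_0^\infty r^2f'(r)^2dr\le\frac34\int_0^\infty f(r)^2dr$.
\end{lemma}

\subsection{Homogeneous solutions to the wave equation}
For $F\in C^\infty(\R^2)$ let $w(t):=S(1-t)F$. For $\re\mu<0$ define
\begin{equation}\label{Emu}
 E_\mu F(y):=\int_0^1s^{-\mu-1}w(s,sy)\,ds .
\end{equation}
If $F\in\sS$, the substitution $s=(1+\tau)^{-1}$ in \eqref{Boxinv} at $t=1$ shows that $\Box^{-1}(t^{\mu-2}F(x/t))=t^\mu(E_\mu F)(x/t)$. On a ball of radius at least one about the origin, $E_\mu F$ depends only on the restriction of $F$ to that ball. Hence, for every smooth $F$,
\begin{equation}\label{BoxE}
 \Box\big(t^\mu(E_\mu F)(x/t)\big)=t^{\mu-2}F(x/t).
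\end{equation}

\begin{lemma}\label{Lem-E}
$(i)$ For smooth $F$, the map $\mu\mapsto E_\mu F\in C^\infty(\R^2)$ extends meromorphically to $\mathbb C$, and \eqref{BoxE} remains true.

$(ii)$ For $m\ge2$, the operators $\<y\>^{-m-1}E_\mu:H^m\to H^{m+1}$ form a meromorphic family on $\{\re\mu<m-1\}$, with simple poles and residues of finite rank.

$(iii)$ For real $\mu\le-2$ and $m\geq0$, $\|E_\mu\|_{H^m\to H^m}\le2\mu^{-2}$.
\end{lemma}

{\bf Proof.}
Let $w_j$ be the homogeneous part of degree $j$ of the Taylor series of $w$ at $(t,x)=(0,0)$, and let $w^\flat:=w-\sum_{j\le m-2}w_j$. Then
\begin{equation}\label{Econt}
 E_\mu F(y)=\sum_{j=0}^{m-2}\frac{w_j(1,y)}{j-\mu}+\int_0^1s^{-\mu-1}w^\flat(s,sy)\,ds ,
\end{equation}
and the integral is holomorphic for $\re\mu<m-1$. As $m$ is arbitrary, this gives $(i)$.

If $F\in H^m$, then $\pa_t^jw\in C([0,1];H^{m+1-j})$. So the space-time derivatives of $w$ of order at most $m-1$ are continuous and bounded by $C\|F\|_{H^m}$. Consequently
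$$|w^\flat(s,sy)|\le Cs^{m-1}\<y\>^{m-1}\|F\|_{H^m},\qquad \|\na_y^{m+1}(w^\flat(s,sy))\|\le Cs^m\|F\|_{H^m}.$$
By interpolation, the $H^{m+1}$ norm of the integral in \eqref{Econt} on the unit ball about $y$ is at most $C\<y\>^{m-1}\|F\|_{H^m}$, locally uniformly in $\mu$. The residues take values in the polynomials of degree at most $m-2$. This proves $(ii)$.

Finally, $\|w(s,s\,\cdot)\|_{H^m}\le s^{-1}(1-s)\|F\|_{H^m}$, which yields $(iii)$. \hfill$\square$\\

For real $\mu$, let $\sH^\mu$ be the space of smooth functions on $([0,\infty)\times\R^2)\setminus\{(0,0)\}$ that are annihilated by a power of $t\pa_t+x\cdot\na-\mu$. These are the finite sums of terms $|(t,x)|^\mu\log^j|(t,x)|$ times a smooth function on the closed half sphere. For $t>0$ they can be written as finite sums
\begin{equation}\label{logform}
 \sum_jt^\mu(\log t)^jF_j(x/t),
\end{equation}
where the $F_j$ and their derivatives grow at most polynomially. Let $\sH_0^\mu\subset\sH^\mu$ consist of the sums \eqref{logform} with $F_j\in\sS$. Differentiation lowers $\mu$ by one, and $\sH^\mu\cdot\sH_0^{\mu'}\subset\sH_0^{\mu+\mu'}$.

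\begin{lemma}\label{Lem-wave}
$(i)$ If $\varphi$ has the form \eqref{logform} with smooth $F_j$, and $\Box\varphi\in\sH^{\mu-2}$, then $\varphi\in\sH^\mu$.

$(ii)$ The map $\Box:\sH^\mu\to\sH^{\mu-2}$ is onto.
\end{lemma}

{\bf Proof.}
$(i)$ We need smoothness up to $(0,x_0)$ for $x_0\neq0$. Let $\ve=|x_0|/4$. The set $\{0\le t\le\ve,\ |x-x_0|\le\ve+t\}$ avoids the origin, and it is a domain of determinacy for data at $t=\ve$. The data and the source are smooth there, hence so is $\varphi$.

$(ii)$ By \eqref{BoxE}, the function
$${\rm Res}_{z=\mu}\ \frac{j!}{(z-\mu)^{j+1}}\,t^z(E_zF)(x/t)$$
has the form \eqref{logform} and is mapped by $\Box$ to $t^{\mu-2}(\log t)^jF(x/t)$. Sum over the terms of the source and apply $(i)$. \hfill$\square$\\

This use of residues is the usual Mellin transform device; see, e.g., \cite{Me93}. We shall combine it with the meromorphic Fredholm theorem.

\begin{lemma}[{\cite[Theorem XIII.13]{RS78}}]\label{Lem-Fred}
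Let $K(\sigma)$ be a meromorphic family of compact operators on a Hilbert space, defined on a connected open set, whose polar coefficients have finite rank. If $1+K(\sigma)$ is invertible at one point, then $(1+K(\sigma))^{-1}$ is meromorphic.
\end{lemma}

\section{Blow-up profiles and approximate solutions}\label{Sec-App}

\subsection{Proof of Theorem \ref{Thm-profile}}
The reflection $x_1\mapsto-x_1$ changes the sign of $\alpha$, so we may assume $v\ge0$. Write $n_\vt:=(\cos\vt,\sin\vt)$ and $h(\vt):=1-v\cos\vt$. For a function $\Theta(\ell,\vt)$, $\ell\ge0$, that is $2\pi$-periodic in $\vt$, set
$$\mathcal I_a(\Theta):=\int_0^\infty\!\!\int_{-\pi}^{\pi}e^{i\ell h(\vt)/a}\Theta\,d\vt\,d\ell,\qquad
\|\Theta\|_*:=\max_{j+k\le2}\sup\,\<\ell\>^2|\pa_\ell^j\pa_\vt^k\Theta| .$$
The following lemma is proved in the Appendix. In it $\delta_0$ is the Dirac mass.

\begin{lemma}\label{Lem-osc}
Let $\varkappa=1$ if $v\ne1$, and $\varkappa=\frac12$ if $v=1$. Then $|\mathcal I_a(\Theta)|\le Ca^\varkappa\|\Theta\|_*$ for $0<a\le1$, and
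$$\lim_{a\to0}a^{-\varkappa}\mathcal I_a(\Theta)=
\begin{cases}
\displaystyle\int_{-\pi}^{\pi}\Big(i\,{\rm p.v.}\frac1h+\pi\delta_0(h)\Big)\Theta(0,\vt)\,d\vt,& v\neq1,\\[3mm]
\displaystyle\sqrt{2\pi}\,e^{i\pi/4}\int_0^\infty\ell^{-\frac12}\Theta(\ell,0)\,d\ell,& v=1.
\end{cases}$$
\end{lemma}

{\it $(i)$ The rescaled equation.}
We seek $P(y)=a^{-1}p(z)$ with $z=(y-ve_1)/a$, and $\omega=a^{-2}$. Let $G=p^2$ and $g=t^{-2}P^2(x/t)$. Then
$$\hat g=e^{-ivt\xi_1}\hat G(at\xi),\qquad \widehat{Y^2g}=\beta^2e^{-ivt\xi_1}\pa_t^2\big(\hat G(at\xi)\big).$$
Insert this into \eqref{Boxinv} at $t=1$ and substitute $\ell=a\tau|\xi|$. We get $H(y)=a^{-2}(\mathcal T_aG)(z)$, where
\begin{equation}\label{Ta}
 \widehat{\mathcal T_aG}(rn_\vt)=a\beta^2\int_0^\infty\sin(\ell/a)\,e^{-iv\ell\cos\vt/a}\,\pa_\ell^2\big(\hat G((r+\ell)n_\vt)\big)\,d\ell .
\end{equation}
The equation $\calL_-P=0$ becomes
\begin{equation}\label{eq-p}
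 -\Dd p+p-\kappa p^3+p\,\mathcal T_a(p^2)=0 .
\end{equation}
The operator $\mathcal T_a$ preserves real functions, and functions even in $z_2$. Hardy's inequality $\int_0^\infty r^{2j+1}(\int_r^\infty|F|)^2dr\le\int_0^\infty r^{2j+3}|F|^2dr$ gives
\begin{equation}\label{Ta-bd}
 \|\mathcal T_aG\|_{H^j}\le C_j\,a\sum_{|\nu|=2}\|z^\nu G\|_{H^{j+1}},\qquad j\ge0 .
\end{equation}

{\it $(ii)$ Reduction to one dimension.}
Let $|b|\le b_0$, where $b_0$ is fixed in step $(iii)$ independently of $a$. Write $p=(Q_*+\ve)(\cdot-be_1)$. Let $\mathcal X^j$ be the space of real functions $f\in(\pa_1Q_*)^\perp$ that are even in $z_2$ and satisfy $\<z\>^6f\in H^j$. Since $L_+$ is a relatively compact perturbation of $1-\Dd$, the description of its kernel shows that $L_+:\mathcal X^6\to\mathcal X^4$ is an isomorphism.

Translate \eqref{eq-p} by $be_1$ and project it onto $(\pa_1Q_*)^\perp$. The result is an equation for $L_+\ve$. Its right-hand side consists of terms at least quadratic in $\ve$, and of a cubic expression in $Q_*+\ve$ whose norm is $\calo(a)$ by \eqref{Ta-bd}. For small $a$ the contraction principle yields a solution with
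\begin{equation}\label{eps-bd}
\|\ve\|_{\mathcal X^6}\le Ca,
\end{equation}
which depends continuously on $b$.

For this $p$, the left-hand side of \eqref{eq-p} is a multiple of $\pa_1Q_*(\cdot-be_1)$. Pairing it with $\pa_1p$, we see that the multiple vanishes if and only if
$$\mathcal F(a,b):=\int\mathcal T_aG\ \pa_1G\,dz=0 .$$

{\it $(iii)$ The force changes sign.}
Define
$$\Theta_{a,b}(\ell,\vt):=-i\cos\vt\ \pa_\ell^2\int_0^\infty r^2\hat G((r+\ell)n_\vt)\overline{\hat G(rn_\vt)}\,dr .$$
As $\Theta_{a,b}(\ell,\vt+\pi)=\overline{\Theta_{a,b}(\ell,\vt)}$, the integral $\int e^{-iv\ell\cos\vt/a}\Theta_{a,b}\,d\vt$ is real. Hence \eqref{Ta} and Plancherel's theorem give
$$\mathcal F(a,b)=(2\pi)^{-2}a\beta^2\,\im\mathcal I_a(\Theta_{a,b}).$$
Let $\Theta_b$ be defined in the same way from $G_b:=Q_*^2(\cdot-be_1)$. By \eqref{eps-bd}, $|\pa^\nu(\hat G-\hat G_b)|\le Ca\<\xi\>^{-6}$ for $|\nu|\le4$, and so $\|\Theta_{a,b}-\Theta_b\|_*\le Ca$. By Lemma \ref{Lem-osc},
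\begin{equation}\label{F0}
 \lim_{a\to0}\frac{(2\pi)^2\mathcal F(a,b)}{\beta^2a^{1+\varkappa}}=\mathcal F_0(b):=\lim_{a\to0}a^{-\varkappa}\,\im\mathcal I_a(\Theta_b).
\end{equation}

With the real function $f_\vt(r):=\widehat{Q_*^2}(rn_\vt)$ we have
$$\Theta_b=-i\cos\vt\ \pa_\ell^2\big(e^{-ib\ell\cos\vt}\Gamma_\vt(\ell)\big),\qquad \Gamma_\vt(\ell):=\int_0^\infty r^2f_\vt(r+\ell)f_\vt(r)\,dr .$$
Integration by parts shows that
\begin{equation}\label{signs}
 \Gamma_\vt(0)>0,\quad \Gamma_\vt'(0)=-\int_0^\infty rf_\vt^2\,dr<0,\quad
 \Gamma_\vt''(0)=\int_0^\infty\big(f_\vt^2-r^2(f_\vt')^2\big)dr>0 .
\end{equation}
The last sign comes from Lemma \ref{Lem-Gauss}, because $f_\vt$ is a multiple of a dilate of $f$.

If $v\neq1$, we use
$$\Theta_b(0,\vt)=-2b\cos^2\vt\,\Gamma_\vt'(0)+i\cos\vt\big(b^2\cos^2\vt\,\Gamma_\vt(0)-\Gamma_\vt''(0)\big).$$
Put $c_1:=-2\,{\rm p.v.}\int h^{-1}\cos^2\vt\,\Gamma'_\vt(0)\,d\vt$.

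\emph{Subsonic case $v<1$.} Here $h>0$, so $\mathcal F_0(b)=c_1b$ with $c_1>0$.

\emph{Supersonic case $v>1$.} The zeros of $h$ are $\pm\vt_*$, where $\cos\vt_*=1/v$. Therefore
$$\mathcal F_0(b)=c_1b+\frac{2\pi}{v\sqrt{v^2-1}}\Big(\frac{b^2}{v^2}\Gamma_{\vt_*}(0)-\Gamma''_{\vt_*}(0)\Big).$$
By \eqref{signs}, this is negative at $b=0$ and positive for large $b$.

\emph{Sonic case $v=1$.} For $\Gamma$ smooth on $[0,\infty)$ and rapidly decreasing with its derivatives, the standard endpoint expansion reads, with principal branches,
$$\int_0^\infty\ell^{-\frac12}e^{-ib\ell}\Gamma(\ell)\,d\ell=\sqrt\pi\Big(\Gamma(0)(ib)^{-\frac12}+\frac12\Gamma'(0)(ib)^{-\frac32}\Big)+\calo(|b|^{-\frac52}).$$
Applying it to $\Gamma_0$, $\Gamma_0'$ and $\Gamma_0''$, we obtain as $|b|\to\infty$
$$\mathcal F_0(b)=\sqrt2\,\pi\,\im\Big[e^{-i\pi/4}\Big(\Gamma_0(0)(ib)^{\frac32}-\frac32\Gamma_0'(0)(ib)^{\frac12}\Big)\Big]+\calo(|b|^{-\frac12}).$$
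The imaginary part equals $\Gamma_0(0)b^{3/2}>0$ for $b>0$, and $\frac32\Gamma_0'(0)|b|^{1/2}<0$ for $b<0$.

In each case we can fix $b_0$ such that $\mathcal F_0$ takes both signs on $[-b_0,b_0]$. By \eqref{F0} and continuity, for every small $a$ there is $b\in[-b_0,b_0]$ with $\mathcal F(a,b)=0$. This solves \eqref{eq-p}.

{\it $(iv)$ Admissibility.}
Estimate \eqref{Ta-bd} loses one derivative, while $(1-\Dd)^{-1}$ gains two. Thus $\<z\>^6p$ and $\mathcal T_a(p^2)$ belong to every $H^j$, and $p\in\sS$ by \eqref{decay}. After rescaling and translation, $\calL_-$ and $\calL_0$ differ from the operators in \eqref{coerQ} by potentials of size $\calo(a)$ in $L^\infty$. Together with \eqref{eps-bd} this gives \eqref{coer}. It remains to set $Q_a(z):=(Q_*+\ve)(-z)$ and $v_a:=v+ab$. \hfill$\square$

\subsection{The linearized profile system}
From now until the proof of Theorem \ref{Thm-realize} is complete, we fix an admissible profile and let constants depend on it. On $(0,\infty)\times\R^2$ set
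$$U_0:=t^{-1}P(x/t),\qquad\Phi_0:=-\Box^{-1}Y(U_0^2),\qquad\Omega_0:=\omega t^{-2}.$$
The function $\Phi_0$ is homogeneous, and it lies in $\sH^{-1}$ by Lemma \ref{Lem-wave}. Since $Y\Phi_0=-t^{-2}H(x/t)$, we have $|\pa^\nu H|\le C\<y\>^{-2-|\nu|}$. Hence \eqref{decay} applies to $\calL_-$ and $\calL_0$.

Let $\Pi$ be the orthogonal projection onto $P^\perp$. By \eqref{coer} and elliptic regularity, $\Pi\calL_0$ and $\calL_-$ are isomorphisms from $H^m\cap P^\perp$ to $H^{m-2}\cap P^\perp$ for $m\geq2$.

\begin{proposition}\label{Prop-lin}
Let $k\ge1$, and let $f_1\in\sH_0^{k-3}$, $f_2\in\sH^{k-3}$ and $f_3\in t^k\R[\log t]$ be real valued. Then there exist real valued $u\in\sH_0^{k-1}$, $\varphi\in\sH^{k-1}$ and $\varpi\in t^{k-2}\R[\log t]$ such that
\begin{equation}\label{lin}
\begin{aligned}
 (-\Dd+\Omega_0-3\kappa U_0^2-Y\Phi_0)u-U_0Y\varphi+\varpi U_0&=f_1,\\
 \Box\varphi+2Y(U_0u)=f_2,\qquad 2\int U_0u\,dx&=f_3 .
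\end{aligned}
\end{equation}
\end{proposition}

{\bf Proof.}
Subtracting $f_3U_0/(2\|P\|^2)$ from $u$, we reduce to $f_3=0$. Lemma \ref{Lem-wave} $(ii)$ then reduces us to $f_2=0$. By linearity we may take $f_1=t^{k-3}(\log t)^jF(x/t)$ with $F\in\sS$.

Let $Y_\mu:=\beta(\mu-y\cdot\na)-\alpha\pa_1$, so that $Y(t^\mu G(x/t))=t^{\mu-1}(Y_\mu G)(x/t)$. For $\sigma\in\mathbb C$ consider
\begin{equation}\label{triple}
 u=t^{\sigma-1}f(x/t),\qquad\varphi=-2t^{\sigma-1}\big(E_{\sigma-1}Y_{\sigma-2}(Pf)\big)(x/t),\qquad\varpi=t^{\sigma-2}\varpi_\sigma ,
\end{equation}
with $f\in P^\perp$. This triple satisfies the last two equations of \eqref{lin} with zero right-hand sides. Since $\kappa=\beta^2-q$, it satisfies the first one with right-hand side $t^{\sigma-3}F(x/t)$ exactly when
\begin{equation}\label{pencil}
 \calL_0f+2P\,\mathcal N(\sigma)(Pf)+\varpi_\sigma P=F,\qquad \mathcal N(\sigma):=Y_{\sigma-1}E_{\sigma-1}Y_{\sigma-2}-\beta^2 .
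\end{equation}
The component along $P$ determines $\varpi_\sigma$. The remaining equation is
$$(1+K(\sigma))f=(\Pi\calL_0)^{-1}\Pi F,\qquad K(\sigma)f:=2(\Pi\calL_0)^{-1}\Pi\big(P\,\mathcal N(\sigma)(Pf)\big).$$

Let $m\ge3$ and $\re\sigma<m-1$. By Lemma \ref{Lem-E} $(ii)$, away from the poles $f\mapsto P\mathcal N(\sigma)(Pf)$ maps $H^m$ into $\<y\>^{-1}H^{m-1}$, which embeds compactly in $H^{m-2}$. So $K(\sigma)$ is a meromorphic family of compact operators on $H^m\cap P^\perp$, with polar parts of finite rank.

Next, $Y^2-\beta^2\Box=\beta^2\Delta+\alpha^2\pa_1^2-2\alpha\beta\pa_1\pa_t$ contains only one time derivative. Since $\Box^{-1}$ commutes with $Y$, for $\re\sigma<0$ we have
$$\mathcal N(\sigma)G=E_{\sigma-2}\big[(\beta^2\Delta+\alpha^2\pa_1^2)G-2\alpha\beta\,\pa_1(\sigma-2-y\cdot\na)G\big].$$
Lemma \ref{Lem-E} $(iii)$ now shows that the norm of $K(\sigma)$ is $\calo(|\sigma|^{-1})$ as $\sigma\to-\infty$ along the real axis.

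By Lemma \ref{Lem-Fred}, \eqref{pencil} has a meromorphic solution $(f_\sigma,\varpi_\sigma)$. The solutions obtained for two values of $m$ agree for very negative $\sigma$, and hence wherever both are defined. So near $\sigma=k$ the function $f_\sigma$ is meromorphic with values in every $H^m$. By Lemma \ref{Lem-E} $(ii)$, the Laurent coefficients of $P\mathcal N(\sigma)(Pf_\sigma)$ belong to $\sS$. By \eqref{pencil} and \eqref{decay}, so do those of $f_\sigma$.

Multiply \eqref{triple}, with $f=f_\sigma$, by $j!(\sigma-k)^{-j-1}$. Take the residue at $\sigma=k$, and then real parts. This gives a solution to \eqref{lin} with $u\in\sH_0^{k-1}$ and $\varpi\in t^{k-2}\R[\log t]$. Finally, $\varphi\in\sH^{k-1}$ by Lemma \ref{Lem-wave} $(i)$. \hfill$\square$

\subsection{An approximate solution with flat error}
Let $J:=(2\pi(r_0+\tilde x_2))^{d-2}$. For functions of $\tilde x$, the Lebesgue measure of $\R^d$ is $J\,d\tilde x$, and $\Delta_{x'}=\pa_2^2+(J'/J)\pa_2$. So the three dimensional problem is a lower order perturbation of the planar one.

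\begin{proposition}\label{Prop-app}
There exist smooth functions $U(t,\tilde x)$, $\Phi(t,\tilde x)$ on $(0,1]\times\R^d$ and $\Omega(t)$ on $(0,1]$, with $\Phi$ and $\Omega$ real, such that the following holds. Set
$$A^\sharp:=(-\pa_t\Phi-\beta|U|^2,\na\Phi),\qquad V:=\bm\cdot A^\sharp,\qquad \mathcal H:=-\Dd+\Omega+V+q|U|^2 .$$

$(i)$ We have $\pa_tA^\sharp+\mathcal D(A^\sharp+\bm|U|^2)=0$ and $i\pa_tU=\mathcal HU+e$, where $\|\pa_t^je\|_{H^k}=\calo(t^\infty)$ for all $j,k$.

$(ii)$ $\Phi(t)$ has compact support. On $\{|\tilde x|\ge r_0/4\}$, $U$ vanishes and $V$ is bounded. For all space-time derivatives,
\begin{equation}\label{app-bd}
 \|\pa^\nu U\|+t\|\pa^\nu U\|_{L^\infty}+t^2\|\pa^\nu V\|_{L^\infty}+t^2|\pa^\nu\Omega|\le C_\nu t^{-|\nu|}.
\end{equation}

$(iii)$ Let $V_0:=t^{-2}(H-\beta^2P^2)(\tilde x/t)$. For $|\tilde x|\le r_0/2$ and all $\nu,N$,
\begin{equation}\label{app-lead}
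 |\pa^\nu(U-U_0)|\le C_{\nu,N}\,t^{-\frac12-|\nu|}\<\tilde x/t\>^{-N},\qquad|V-V_0|+|\Omega-\Omega_0|\le Ct^{-\frac32}.
\end{equation}
\end{proposition}

{\bf Proof.}
In the first two steps we write $x$ for $\tilde x$, and $\Dd$, $\Box$ denote the planar operators. In view of \eqref{ZR2}, consider the residuals
\begin{align*}
 \calR^1&:=i\pa_tU+\Dd U+\delta_2(J'/J)\pa_2U-\Omega U+(\kappa|U|^2+Y\Phi)U,\\
 \calR^2&:=\Box\Phi-(J'/J)\pa_2\Phi+Y|U|^2,\\
 \calR^3&:=J(0)^{-1}\int|U|^2J\,dx-\|P\|^2 .
\end{align*}

{\it Step 1. Formal series.}
Replace $J'/J$ by its Taylor series at $x_2=0$, and insert formal sums $U=\sum U_k$, $\Phi=\sum\Phi_k$, $\Omega=\sum\Omega_k$ with
$$U_k\in\sH_0^{k-1},\qquad\Phi_k\in\sH^{k-1},\qquad\Omega_k\in t^{k-2}\R[\log t].$$
Sorting by degree gives components $\calR^1_k\in\sH_0^{k-3}$, $\calR^2_k\in\sH^{k-3}$ and $\calR^3_k\in t^k\R[\log t]$, which involve only terms of index at most $k$. They vanish for $k=0$ by the choice of $U_0,\Phi_0,\Omega_0$.

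Let $k\ge1$, and suppose that the terms of index less than $k$ have been chosen so that the components of index less than $k$ vanish. Let $r^l$ be the value of $\calR^l_k$ when the terms of index $k$ are set to zero. The operators $i\pa_t$ and $(J'/J)\pa_2$ lower the degree by at most one, so they contribute to $\calR_k^l$ only through $r^l$. Therefore the equations $\re\calR^1_k=\calR^2_k=\calR^3_k=0$ are exactly \eqref{lin} for
$$(u,\varphi,\varpi)=(\re U_k,\Phi_k,\Omega_k),\qquad(f_1,f_2,f_3)=(\re r^1,-r^2,-r^3).$$
They are solved by Proposition \ref{Prop-lin}. The remaining equation is
\begin{equation}\label{imag}
 (-\Dd+\Omega_0-\kappa U_0^2-Y\Phi_0)\,\im U_k=\im r^1 .
\end{equation}
In the variable $y=x/t$ its operator is $t^{-2}\calL_-$. The identity
$$\pa_t\calR^3=2J(0)^{-1}\,\im\int\calR^1\,\bar UJ\,dx$$
holds for formal series. Its component of degree $k-2$ gives $2\int U_0\,\im r^1dx=\pa_t\calR^3_{k-1}=0$. So the coefficient of each power of $\log t$ in $\im r^1$ is orthogonal to $P$. By the invertibility of $\calL_-$ on $P^\perp$ and \eqref{decay}, equation \eqref{imag} has a solution in $\sH_0^{k-1}$. This completes the induction.

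{\it Step 2. Summation.}
On $(0,1]\times\{|x|\le r_0/2\}$ define the classes $\Sigma^\mu$ and $\Sigma_0^\mu$ by the respective bounds
$$|\pa^\nu f|\le C_\nu|(t,x)|^{\mu-|\nu|},\qquad|\pa^\nu f|\le C_{\nu,N}\,t^{\mu-|\nu|}\<x/t\>^{-N},$$
required for all $\nu$ and $N$. Then $\Sigma_0^\mu\subset\Sigma^\mu$ and $\Sigma^\mu\cdot\Sigma_0^{\mu'}\subset\Sigma_0^{\mu+\mu'}$. Moreover, $\sH^\mu\subset\Sigma^{\mu-1/4}$ and $\sH_0^\mu\subset\Sigma_0^{\mu-1/4}$.

Let $\chi$ be smooth, supported in the unit ball of $\R^{1+2}$, and equal to one near the origin. The functions $\chi(t/\ve,x/\ve)$ are bounded in $\Sigma^0$ uniformly in $\ve$. So we can choose $\ve_k\downarrow0$, $\ve_0\le r_0/4$, such that, with $\chi_k:=\chi(t/\ve_k,x/\ve_k)$, the first $k$ seminorms of $\chi_kU_k$ in $\Sigma_0^{k-3/2}$ and of $\chi_k\Phi_k$ in $\Sigma^{k-3/2}$ are at most $2^{-k}$. We also arrange that $|\pa_t^j(\chi_k(t,0)\Omega_k)|\le2^{-k}t^{k-5/2-j}$ for $j\le k$. Set
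$$U:=\sum\chi_kU_k,\qquad\Phi^\sharp:=\sum\chi_k\Phi_k,\qquad\Omega:=\sum\chi_k(t,0)\Omega_k .$$
For every $K$ we then have
$$U-\sum_{k<K}U_k\in\Sigma_0^{K-\frac32},\quad\Phi^\sharp-\sum_{k<K}\Phi_k\in\Sigma^{K-\frac32},\quad\pa_t^j\Big(\Omega-\sum_{k<K}\Omega_k\Big)=\calo(t^{K-\frac52-j}).$$
By Step 1, the residuals of $(U,\Phi^\sharp,\Omega)$ satisfy $\calR^1\in\Sigma_0^\mu$ and $\calR^2\in\Sigma^\mu$ for every $\mu$.

{\it Step 3. Removal of the acoustic error.}
Regarded as a function on $[0,1]\times\R^d$, the residual $\calR^2$ is smooth and compactly supported. It vanishes to infinite order on $\{t=0,\ \tilde x=0\}$. Let $\Phi^\flat$ solve $\Box\Phi^\flat=-\calR^2$ on $[0,1]\times\R^d$ with zero data at $t=0$. It is smooth, compactly supported, and a function of $(t,\tilde x)$. Each of its derivatives at $t=0$ is a finite combination of derivatives of $\calR^2$. Hence $\Phi^\flat$ also vanishes to infinite order on that set, and $UY\Phi^\flat\in\Sigma_0^\mu$ for every $\mu$.

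With $\Phi:=\Phi^\sharp+\Phi^\flat$ and $e:=\calR^1+UY\Phi^\flat$ we obtain $(i)$. Since $V=-Y\Phi-\beta^2|U|^2$, assertions $(ii)$ and $(iii)$ follow from Step 2 with $K=1$. \hfill$\square$

\section{Uniform estimates of approximating solutions}\label{Sec-Unif}

\subsection{Main results}
Let $\theta_0$ be a primitive of $\Omega$, and let $W:=e^{i\theta_0}U$. Take $t_n\downarrow0$, and let $(\psi_n,A_n)$ be the smooth solution to \eqref{ZR1} with
$$\psi_n(t_n)=W(t_n),\qquad A_n(t_n)=A^\sharp(t_n),\qquad \phi_n(t_n)=\Phi(t_n).$$
By uniqueness, $\psi_n$ is a function of $(t,\tilde x)$. We follow this solution for $t\ge t_n$, that is, away from the singularity. Dropping the index $n$, we put
$$w:=\psi-W,\qquad B:=A-A^\sharp,\qquad\eta:=\bm\cdot B,\qquad\varsigma:=|\psi|^2-|U|^2,$$
$$D_k:=\|w\|_{H^{k+2}}+\|\pa_tw\|_{H^k}+\|B\|_{H^{k+1}}+\|\pa_tB\|_{H^k},\qquad k\ge-1 .$$
Note that
\begin{equation}\label{eq-B}
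 \pa_tB+\mathcal D(B+\bm\varsigma)=0 .
\end{equation}
All constants in this section, including those in $\calo(t^\infty)$, are independent of $n$.

\begin{theorem}[Uniform estimates]\label{Thm-unif}
There exists $t_0>0$ such that, whenever $t_n<t_0$, the solution exists on $[t_n,t_0]$ and satisfies $D_k(t)\le C_{k,N}t^N$ there for all $k$ and $N$.
\end{theorem}

\begin{proposition}[Bootstrap]\label{Prop-boot}
There exist $t_1>0$ and constants $C_{k,N}$ with the following property. If $t_n\le t^*\le t_1$ and the solution satisfies
\begin{equation}\label{boot}
 D_2(t)\le t^2\qquad\text{on }[t_n,t^*],
\end{equation}
then $D_k(t)\le C_{k,N}t^N$ on $[t_n,t^*]$ for all $k$ and $N$.
\end{proposition}

In Subsections \ref{Sub-mod}--\ref{Sub-high} we assume \eqref{boot}, with $t_1$ small.

\subsection{Geometrical decomposition}\label{Sub-mod}
Only the phase needs to be modulated. By \eqref{app-lead}, $\|U(t)\|^2\to J(0)\|P\|^2$ as $t\to0$, so \eqref{boot} keeps $\<\psi,U\>$ away from zero. Let $\theta$ be its smooth argument with $\theta(t_n)=\theta_0(t_n)$, and write
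\begin{equation}\label{dec}
 \psi=e^{i\theta}(U+R),\qquad\im\<R,U\>=0,\qquad\gamma:=\theta'-\Omega .
\end{equation}
The remainder solves
\begin{equation}\label{eq-R}
 i\pa_tR=Z+\gamma(U+R)-e,\qquad Z:=\mathcal HR+(q\varsigma+\eta)(U+R),
\end{equation}
and $\varsigma=2\re(\bar UR)+|R|^2$. Set
$$\|R\|_t^2:=\|\na R\|^2+t^{-2}\|R\|^2,\qquad X^2:=\|R\|_t^2+\|B\|^2 .$$
By \eqref{boot}, $|e^{i\theta}-e^{i\theta_0}|\le Ct^2$, and hence $X\le Ct\le1$. The Gagliardo--Nirenberg inequality and Proposition \ref{Prop-app} give
\begin{equation}\label{basic}
 \|R\|_{L^4}^2\le Ct^{\frac12}X^2,\qquad\|UR\|+\|\varsigma\|+\|\eta\|\le CX,\qquad\|\mathcal HU\|\le Ct^{-1}.
\end{equation}
The last bound holds because $\mathcal HU=i\pa_tU-e$. It is better by a factor $t$ than the size of the individual terms of $\mathcal HU$.

\begin{lemma}\label{Lem-mod}
We have $|\gamma|\le Ct^{-1}X+\calo(t^\infty)$ and $|\<R,U\>|\le t^2X^2+\calo(t^\infty)$.
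\end{lemma}

{\bf Proof.}
Differentiating the orthogonality condition in \eqref{dec} we find
$$\gamma\,\re\<U+R,U\>=-\re\<Z,U\>+\re\<e,U\>+\im\<R,\pa_tU\>.$$
The coefficient of $\gamma$ is bounded from below, and $|\<R,\pa_tU\>|\le CX$. By \eqref{basic},
$$|\<Z,U\>|\le\|R\|\|\mathcal HU\|+\|q\varsigma+\eta\|\,\|U\|_{L^\infty}\|U+R\|\le Ct^{-1}X.$$
This proves the first bound. Conservation of $\|\psi\|$ gives
$$2\<R,U\>+\|R\|^2=\|U(t_n)\|^2-\|U(t)\|^2 .$$
The right-hand side is $\calo(t^\infty)$, since $\frac d{dt}\|U\|^2=2\,\im\<e,U\>$. \hfill$\square$

\subsection{Generalized energy}
Let $\Lambda_t:=(1-t^2\Delta)^{-1/2}$. For a large constant $M$ define
\begin{equation}\label{def-I}
 I:=\<\mathcal HR,R\>+\int\Big(\frac q2\varsigma^2+\eta\varsigma+\frac12|B|^2\Big)dx+M\|\Lambda_tB\|^2 .
\end{equation}
The last term penalizes the acoustic remainder at frequencies up to $t^{-1}$. It reduces coercivity to that of the frozen operators $\calL_0$ and $\calL_-$. Its cost is acceptable, because sound waves with these frequencies evolve on time scales no shorter than $t$.

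\begin{lemma}\label{Lem-coer}
If $M$ is large and $t_1$ is small, then $I\ge cX^2-\calo(t^\infty)$.
\end{lemma}

{\bf Proof.}
Let $\mathcal Q(R):=\<\mathcal HR,R\>+2q\|\re(\bar UR)\|^2$. We first show that
\begin{equation}\label{coerR}
 \mathcal Q(R)\ge c\|R\|_t^2-Ct^{-2}|\<R,U\>|^2 .
\end{equation}
Take smooth functions $\chi_1,\chi_2$ of $\tilde x$ with $\chi_1^2+\chi_2^2=1$, where $\chi_1=1$ for $|\tilde x|\le r_0/4$ and $\chi_1=0$ for $|\tilde x|\ge r_0/2$. Then
$$\mathcal Q(R)=\mathcal Q(\chi_1R)+\mathcal Q(\chi_2R)+\calo(\|R\|^2).$$
By Proposition \ref{Prop-app} $(ii)$ and $(iii)$, $\mathcal Q(\chi_2R)\ge c\|\chi_2R\|_t^2$.

Define $\ve=\ve_1+i\ve_2\in H^1(\R^2)$ by $J^{1/2}\chi_1R=t^{-1}\ve(\tilde x/t)$. Derivatives falling on $J$ produce errors $\calo(t\|R\|_t^2)$. So \eqref{app-lead} gives
\begin{align*}
 \mathcal Q(\chi_1R)&=t^{-2}\big(\<\calL_0\ve_1,\ve_1\>+\<\calL_-\ve_2,\ve_2\>\big)+\calo(t^{\frac12}\|R\|_t^2),\\
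 \<\ve,P\>&=J(0)^{-\frac12}\<R,U\>+\calo(t^{\frac12}\|R\|).
\end{align*}
Now \eqref{coer} yields \eqref{coerR}.

By \eqref{basic}, the terms of $I$ of degree three and four in $(R,B)$ are $\calo(t^{1/2}X^2)$. For the quadratic coupling term we use \eqref{app-bd}:
$$\Big|\int\eta\,\re(\bar UR)\,dx\Big|\le C\|\Lambda_tB\|\big(\|UR\|+t\|\na(\bar UR)\|\big)\le C\|\Lambda_tB\|\,\|R\|_t .$$
For large $M$ it is absorbed by $\frac c2\|R\|_t^2+M\|\Lambda_tB\|^2$. We conclude by \eqref{coerR} and Lemma \ref{Lem-mod}. \hfill$\square$

\begin{lemma}\label{Lem-dI}
We have $I'\le Ct^{-1}X^2+\calo(t^\infty)$.
\end{lemma}

{\bf Proof.}
Differentiating \eqref{def-I} we get
\begin{align*}
 I'={}&2\re\<Z,\pa_tR\>+\<(\pa_t\mathcal H)R,R\>+2\int(q\varsigma+\eta)\,\re(\pa_t\bar U\,R)\,dx\\
 &+\<B+\bm\varsigma,\pa_tB\>+M\frac d{dt}\|\Lambda_tB\|^2 .
\end{align*}
The second and third terms are at most $Ct^{-1}X^2$, by \eqref{app-bd} and \eqref{basic}. The fourth vanishes by \eqref{eq-B}, since $\mathcal D$ is skew-adjoint. The symbol of $\Lambda_t$ decreases in $t$, and $\Lambda_t\mathcal D$ has norm at most $t^{-1}$ on $L^2$. So the fifth term is at most $2Mt^{-1}\|B\|\|B+\bm\varsigma\|\le Ct^{-1}X^2$.

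In the first term we insert \eqref{eq-R}. We have $\re\<Z,iZ\>=0$ and $\im\<Z,U+R\>=\im\<R,\mathcal HU\>$. Hence
$$|\re\<Z,\pa_tR\>|\le|\gamma|\,\|R\|\,\|\mathcal HU\|+\|Z\|_{H^{-1}}\|e\|_{H^1}.$$
Since $\|Z\|_{H^{-1}}\le Ct^{-1}$, the result follows from Lemma \ref{Lem-mod} and \eqref{basic}. \hfill$\square$\\

Together the two lemmas give $I'\le C_0t^{-1}I+C_Nt^N$, with $C_0$ independent of $N$. Since $I(t_n)=0$, for $N>C_0$ we obtain
\begin{equation}\label{Gron}
 I(t)\le C_N\int_{t_n}^t(t/s)^{C_0}s^N\,ds\le C_Nt^{N+1}.
\end{equation}
This is where the flatness of $e$ is used. It follows that $X$, $\gamma$ and $\theta-\theta_0$ are $\calo(t^\infty)$, and therefore
\begin{equation}\label{low}
 \|w\|_{H^1}+\|B\|=\calo(t^\infty).
\end{equation}

\subsection{Proof of Proposition \ref{Prop-boot}}\label{Sub-high}
We avoid a loss of derivatives by differentiating in time, as in \cite{OT92}. Fix $k\ge2$. Below, $C$ and the exponent $L$ may depend on $k$. The equation for $w$ is
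\begin{equation}\label{eq-w}
 i\pa_tw=\mathcal Mw+F_0,\qquad\mathcal Mw:=-\Dd w+(V+2q|W|^2)w+qW^2\bar w,
\end{equation}
where
$$F_0:=\eta(W+w)+q\big(2W|w|^2+\bar Ww^2+|w|^2w\big)-e^{i\theta_0}e .$$
The operator $\mathcal M$ is symmetric for $\re\<\cdot,\cdot\>$. Every derivative of $V$ and $W$ is bounded by a power of $t^{-1}$. By \eqref{boot}, the functions $w,\pa_tw,B,\pa_tB$ are bounded in $L^\infty$.

From \eqref{eq-B}, \eqref{low} and \eqref{eq-w} we get $D_{-1}=\calo(t^\infty)$. Since $D_{k-1}\le CD_k^{k/(k+1)}D_{-1}^{1/(k+1)}$, for any $L$ and $\epsilon>0$ we have
\begin{equation}\label{absorb}
 t^{-L}D_{k-1}\le\epsilon D_k+\calo(t^\infty).
\end{equation}
Thus only the coefficients of the top order terms matter.

We use the Moser inequality $\|fg\|_{H^j}\le C(\|f\|_{L^\infty}\|g\|_{H^j}+\|g\|_{L^\infty}\|f\|_{H^j})$ and the bound
$$\|Wf\|_{H^j}\le Ct^{-1}\|f\|_{H^j}+Ct^{-L}\|f\|_{H^{j-1}} .$$
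They give
\begin{align}
 \|\pa_tF_0\|_{H^k}+\|\varsigma\|_{H^{k+2}}&\le Ct^{-1}D_k+Ct^{-L}D_{k-1}+\calo(t^\infty),\label{top}\\
 \|F_0\|_{H^k}+\|\varsigma\|_{H^{k+1}}&\le Ct^{-L}D_{k-1}+\calo(t^\infty).\label{sub}
\end{align}
For a spatial multi-index $|\nu|=k-1$, the function $\zeta_\nu:=\pa^\nu\pa_tw$ solves
$$i\pa_t\zeta_\nu=\mathcal M\zeta_\nu+F_\nu,\qquad F_\nu:=\pa^\nu\big(\pa_tF_0+(\pa_t\mathcal M)w\big)+[\pa^\nu,\mathcal M]\pa_tw .$$
By \eqref{absorb} and \eqref{top}, $\|F_\nu\|_{H^1}\le Ct^{-1}D_k+\calo(t^\infty)$. Define
$$I_k:=\|B\|_{H^{k+1}}^2+\sum_{|\nu|=k-1}\re\<\mathcal M\zeta_\nu,\zeta_\nu\>.$$
Reading \eqref{eq-w} as an elliptic equation for $w$, and using \eqref{eq-B} and \eqref{sub}, we have
$$D_k\le C\big(\|B\|_{H^{k+1}}+\|\na^k\pa_tw\|\big)+Ct^{-L}D_{k-1}+\calo(t^\infty).$$
The potential terms in $I_k$ are $\calo(t^{-L}D_{k-1}^2)$. Hence, by \eqref{absorb},
\begin{equation}\label{DkIk}
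 D_k^2\le CI_k+\calo(t^\infty).
\end{equation}
On the other hand,
$$I_k'=-2\big(B,\mathcal D(\bm\varsigma)\big)_{H^{k+1}}+\sum_{|\nu|=k-1}\Big(\re\<(\pa_t\mathcal M)\zeta_\nu,\zeta_\nu\>-2\re\<\mathcal M\zeta_\nu,iF_\nu\>\Big).$$
The middle terms are $\calo(t^{-L}D_{k-1}^2)$, and $\|\mathcal M\zeta_\nu\|_{H^{-1}}\le CD_k+Ct^{-L}D_{k-1}$. So \eqref{absorb}, \eqref{top} and \eqref{DkIk} yield
$$I_k'\le Ct^{-1}D_k^2+\calo(t^\infty)\le C_kt^{-1}I_k+\calo(t^\infty).$$
At time $t_n$ we have $B=0$ and $\pa_tw=ie^{i\theta_0}e$, so $I_k(t_n)=\calo(t_n^\infty)$. Integrating as in \eqref{Gron} and using \eqref{DkIk}, we conclude that $D_k=\calo(t^\infty)$. The time $t_1$ was fixed before $k$, and the proof is complete. \hfill$\square$

\subsection{Proof of Theorem \ref{Thm-unif}}
We have $D_2(t_n)=\|e(t_n)\|_{H^2}$. Choose $t_0\le t_1$ such that $C_{2,3}t_0\le\frac12$ and $\|e(t)\|_{H^2}\le\frac12t^2$ on $(0,t_0]$. On any interval $[t_n,t^*]\subset[t_n,t_0]$ where \eqref{boot} holds, Proposition \ref{Prop-boot} improves it to $D_2\le\frac12t^2$. By Theorem \ref{Thm-LWP}, the solution can be continued as long as \eqref{boot} holds. By continuity, \eqref{boot} therefore holds on $[t_n,t_0]$, and Proposition \ref{Prop-boot} gives the result. \hfill$\square$

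\section{Proof of main results}\label{Sec-Proof}

{\bf Proof of Theorem \ref{Thm-realize}.}
By Theorem \ref{Thm-unif}, the differences $\psi_n-W$ and $A_n-A^\sharp$ and their time derivatives are $\calo(t^\infty)$ in every $H^k$, uniformly in $n$. Integrating the last equation of \eqref{ZR} from $t_n$, we see that the same is true for $\phi_n-\Phi$.

By the theorems of Rellich and Arzel\`a--Ascoli, a subsequence of $(\psi_n,\rho_n,\phi_n)$ converges in $C_{loc}((0,t_0];H^k_{loc})$ for every $k$. The limit solves \eqref{ZR} and obeys the same bounds. It is thus locally Lipschitz in time with values in every $H^k$, and by the equations it is a smooth solution. Finally, $\|\psi-W\|_{H^1}=\calo(t^\infty)$ and \eqref{app-lead} give the required estimate, since $U=0$ and $U_0$ is $\calo(t^\infty)$ in $H^1$ on $\{|\tilde x|\ge r_0/4\}$. \hfill$\square$\\

{\bf Proof of Theorem \ref{Thm-blowup}.}
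Apply Theorem \ref{Thm-realize} to the profile of Theorem \ref{Thm-profile}, and then apply \eqref{reverse} with $T=t_0$. As $Q_a$ is even in its second variable, this gives \eqref{asym} for $c_g=0$. For general $c_g$ we restore the unimodular factor removed in Section 2. Its time dependent part is absorbed in $\theta$. Its spatial part equals $1+\calo(|x_1|)$ and has bounded gradient, so it contributes $\calo(T-t)$ to \eqref{asym}. \hfill$\square$\\

{\bf Proof of Theorem \ref{Thm-GWP}.}
Write $g=|\psi|^2$ and $u=\na\phi$. Direct differentiation shows that \eqref{ZR1} conserves $\|\psi\|^2$ and
$$\mathcal E:=\int\Big(|\na_\delta\psi|^2+\frac q2g^2+(\bm\cdot A)g+\frac12|A|^2\Big)dx,\qquad
\mathcal P:=\int\big(\im(\bar\psi\pa_1\psi)+\rho u_1\big)dx .$$
For $|s|<1$, let $\mathsf S$ be the positive symmetric matrix with $\mathsf SA\cdot A=|A|^2-2s\rho u_1$. Set $\psi_s:=e^{-isx_1/(2\delta_1)}\psi$ and $A_s:=A+g\,\mathsf S^{-1}\bm$. Completing squares, we get
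\begin{equation}\label{square}
 \mathcal E-s\mathcal P+\frac{s^2}{4\delta_1}\|\psi\|^2=\|\na_\delta\psi_s\|^2-\frac{k(s)-q}2\|\psi\|_{L^4}^4+\frac12\<\mathsf SA_s,A_s\>,
\end{equation}
where
$$k(s):=\bm\cdot\mathsf S^{-1}\bm=\beta^2+\frac{(\alpha+s\beta)^2}{1-s^2}=\alpha^2+\frac{(\beta+s\alpha)^2}{1-s^2}.$$
Thus $\inf_{|s|<1}k(s)=\max\{\alpha^2,\beta^2\}$. After a change of variables, the sharp Gagliardo--Nirenberg inequality \cite{W83} reads
\begin{equation}\label{GN}
 \frac12\|f\|_{L^4}^4\le\frac{\|f\|^2}{\sqrt{\delta_1\delta_2}\,\|Q\|^2}\|\na_\delta f\|^2 .
\end{equation}
Under \eqref{subcrit}, choose $s$ with $(k(s)-q)\|\psi\|^2<\sqrt{\delta_1\delta_2}\|Q\|^2$. Then \eqref{square} and \eqref{GN} bound $\|\psi\|_{H^1}+\|A\|$, and Theorem \ref{Thm-LWP} applies.

Now let $|\alpha|<|\beta|$, and suppose that equality holds in \eqref{subcrit}. We adapt an argument of \cite{GM2}. For $s=v$ we have $k(v)=\beta^2$ and $A_v=(\rho+\beta g,u)$. By \eqref{square} and \eqref{GN}, $A_v$ is bounded in $L^2$. Since
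$$(\pa_t+v\pa_1)\rho=-{\rm div}\,u+v\pa_1(\rho+\beta g),$$
the function $\rho$, and hence $g$, is bounded in $H^{-1}$ on bounded time intervals.

In the plane, the indicator of a square of side $r$ is dominated by a function whose $H^1$ norm tends to zero with $r$. As $g\geq0$, for each $\epsilon>0$ there is $r>0$ such that the integral of $g$ over any such square is at most $\epsilon$. Summing the Gagliardo--Nirenberg inequality over a tiling by these squares, we obtain
$$\|\psi\|_{L^4}^4\le C\epsilon\big(\|\na\psi_v\|^2+r^{-2}\|\psi\|^2\big).$$
For small $\epsilon$, \eqref{square} bounds $\|\psi\|_{H^1}+\|A\|$ on bounded time intervals. So the solution is global. \hfill$\square$\\

{\bf Proof of Corollary \ref{Cor}.}
If $q\ge\beta^2$, then \eqref{subcrit} holds for all data. If $q<\beta^2$, Theorem \ref{Thm-GWP} excludes blow-up for $\|\psi\|<\|Q_*\|$, and also for $\|\psi\|=\|Q_*\|$ when $|\alpha|<|\beta|$. The solutions of Theorem \ref{Thm-blowup} satisfy $\|\psi\|=\|Q_a\|$, which tends to $\|Q_*\|$ as $a\to0$. \hfill$\square$

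\section{Appendix}

{\bf Proof of Theorem \ref{Thm-LWP}.}
The arguments are those used for the Zakharov system in \cite{OT92,AA84}. Let $k\ge1$. On bounded time intervals, a solution to $i\pa_t\tilde\psi+\Dd\tilde\psi=F$ satisfies
\begin{equation}\label{linS}
 \|\tilde\psi(t)\|_{H^{k+2}}+\|\pa_t\tilde\psi(t)\|_{H^k}\le C\Big(\|\tilde\psi(0)\|_{H^{k+2}}+\|F(0)\|_{H^k}+\int_0^t\|\pa_tF\|_{H^k}ds\Big).
\end{equation}
Indeed, one estimates $\pa_t\tilde\psi$ by Duhamel's formula and then $\Dd\tilde\psi$ by the equation.

Given $\psi\in C_tH^{k+2}\cap C^1_tH^k$ with the prescribed initial value, solve the linear equation for $A$ in \eqref{ZR1}. Then
\begin{equation}\label{linA}
 \|A(t)\|_{H^{k+1}}\le\|A(0)\|_{H^{k+1}}+C\int_0^t\||\psi|^2\|_{H^{k+2}}ds .
\end{equation}
Put $F:=(q|\psi|^2+\bm\cdot A)\psi$ and $N_k:=\|\psi\|_{H^{k+2}}+\|\pa_t\psi\|_{H^k}+\|A\|_{H^{k+1}}$. For $d\le3$ we have $\|fg\|_{H^k}\le C(\|f\|_{H^2}\|g\|_{H^k}+\|f\|_{H^{k+1}}\|g\|_{H^1})$. Hence
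\begin{equation}\label{tame}
 \|\pa_tF\|_{H^k}+\||\psi|^2\|_{H^{k+2}}\le C(N_1)N_k ,
\end{equation}
with corresponding Lipschitz bounds on bounded sets. Since $F(0)$ is fixed by the data, $\psi\mapsto\tilde\psi$ is a contraction for short times. By \eqref{linS}--\eqref{tame} and Gronwall's inequality, every $N_k$ stays finite as long as $N_1$ is bounded. This proves the first two assertions.

Let $d=2$, and suppose that $\|\psi\|_{H^1}+\|A\|$ is bounded on a bounded interval. With $n:=\bm\cdot A$, the function $\zeta:=\pa_t\psi$ solves
$$i\pa_t\zeta+\Dd\zeta=(n+q|\psi|^2)\zeta+\big(\pa_tn+2q\,\re(\bar\psi\zeta)\big)\psi .$$
Let $y_0:=2+\|\zeta\|^2+\|A\|_{H^1}^2$. The equations give $\|\psi\|_{H^2}+\|\pa_tn\|\le Cy_0^{1/2}$. The real potential $n+q|\psi|^2$ does not contribute to $\frac d{dt}\|\zeta\|^2$. Therefore
$$y_0'\le C(1+\|\psi\|_{L^\infty}^2)y_0\le Cy_0\log y_0 ,$$
where we used the Brezis--Gallou\"et inequality \cite{BG80}, namely $\|\psi\|^2_{L^\infty}\le C\log(2+\|\psi\|_{H^2})$ on bounded subsets of $H^1$. So $y_0$ is bounded.

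Next let $y_1:=1+\|\na\zeta\|^2+\|A\|_{H^2}^2$. Then
$$\|\psi\|_{H^3}+\|\pa_tn\|_{H^1}+\|\na n\|_{L^4}\|\zeta\|_{L^4}\le Cy_1^{\frac12}.$$
The same computation with one more derivative gives $y_1'\le Cy_1$. Hence $N_1$ is bounded. \hfill$\square$\\

{\bf Proof of Lemma \ref{Lem-Gauss}.}
Let $\mathcal C$ be the closure in $H^1(\R^2)$ of the finite sums $\sum c_je^{-s_j|x|^2}$ with $c_j\ge0$ and $s_j>0$. We claim that $Q\in\mathcal C$. The map
$$\mathcal Gu:=(1-\Delta)^{-1}u^3=\int_0^\infty e^{-\tau}e^{\tau\Delta}u^3\,d\tau$$
is continuous on $H^1$. It preserves the closed convex cone $\mathcal C$, because products and heat evolutions of centered Gaussians are centered Gaussians.

By the compact embedding of radial $H^1$ functions in $L^4$, the functional $\int u^4$ attains its maximum on $\{u\in\mathcal C:\|u\|_{H^1}\le1\}$ at some $u$ of norm one. Let $\tilde u:=\mathcal Gu/\|\mathcal Gu\|_{H^1}$. By maximality and convexity,
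$$0\ge\int(\tilde u^4-u^4)\,dx\ge4\int u^3(\tilde u-u)\,dx=4\|\mathcal Gu\|_{H^1}\big(1-(\tilde u,u)_{H^1}\big).$$
Hence $\tilde u=u$. So a multiple of $u$ is a positive radial solution to the equation of $Q$. By uniqueness \cite{K89} it equals $Q$, which proves the claim.

It follows that $Q^2$ is a limit in $L^1\cap L^2$ of positive sums of Gaussians. Thus $f$ is a limit of sums $\sum c_je^{-s_jr^2}$ with $c_j\ge0$, uniformly and in $L^2(r\,dr)$, and hence in $L^2(dr)$. For $s,s'>0$,
$$\int_0^\infty r^2(e^{-sr^2})'(e^{-s'r^2})'\,dr=\frac{3ss'}{(s+s')^2}\int_0^\infty e^{-(s+s')r^2}dr\le\frac34\int_0^\infty e^{-sr^2}e^{-s'r^2}dr .$$
So the inequality holds for the approximating sums. It passes to $f$ by weak lower semicontinuity. \hfill$\square$\\

{\bf Proof of Lemma \ref{Lem-osc}.}
We use a partition of unity in $\vt$. Where $h\ne0$, two integrations by parts in $\ell$ give
$$\int_0^\infty e^{i\ell h/a}\Theta\,d\ell=\frac{ia}h\Theta(0,\vt)+\calo(a^2\|\Theta\|_*).$$
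This settles the case $v<1$. In the other cases it allows us to assume that $\Theta$ is supported near the zeros of $h$.

If $v>1$, then $h'\neq0$ there. Substitute $\ell=a\tau$. Two integrations by parts in $\vt$ show that $|\int e^{i\tau h}\Theta(a\tau,\vt)\,d\vt|\le C\<\tau\>^{-2}\|\Theta\|_*$. The result follows from dominated convergence and the distributional identity $\int_0^\infty e^{i\tau h}d\tau=i\,{\rm p.v.}\frac1h+\pi\delta_0(h)$.

If $v=1$, the only zero is $\vt=0$, with $h'(0)=0$ and $h''(0)=1$. By van der Corput's lemma,
$$a^{-\frac12}\Big|\int e^{i\ell h/a}\Theta\,d\vt\Big|\le C\ell^{-\frac12}\<\ell\>^{-2}\|\Theta\|_* .$$
By stationary phase, $a^{-1/2}\int e^{i\ell h/a}\Theta\,d\vt$ tends to $\sqrt{2\pi/\ell}\,e^{i\pi/4}\Theta(\ell,0)$ for each $\ell>0$. Dominated convergence finishes the proof. \hfill$\square$

\end{document}
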